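\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ag}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
\Large{Siegel modular functions from lattices of small rank}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Theta series of even unimodular lattices are Siegel modular forms in every degree $g$. When the rank is smaller than $g$ they are singular forms, and their number does not grow with $g$. We prove that lattices of rank $O(\log g\log\log g)$ nevertheless suffice to generate the field of Siegel modular functions of degree $g$. We also determine, up to a constant factor, the least weight in which there are $g(g+1)/2+1$ algebraically independent modular forms of level one: its order is $\sqrt{\log g/\log\log g}$.
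\end{abstract}

\section{Introduction}

An even unimodular lattice $L$ of rank $2k$ has in each degree $g$ a theta series
\begin{align*}
\Theta_L(\tau)=\sum_{\phi\in\Hom(\ZZ^g,L)}\exp\big(\pi i\tr(T_\phi\tau)\big).
\end{align*}
Here $\tau$ lies in the Siegel upper half space $\HH_g$, and $T_\phi$ is the Gram matrix of $\phi(e_1),\dots,\phi(e_g)$. The integer $k$ is a multiple of $4$, and $\Theta_L$ is a modular form of weight $k$ for $\Gamma_g=Sp_{2g}(\ZZ)$.

The quotient $\Ag_g=\Gamma_g\backslash\HH_g$ is the moduli space of principally polarized abelian varieties. Its dimension is $N=g(g+1)/2$, and its function field $\KK_g$ is the field of Siegel modular functions. In \cite{si} Siegel showed that $\KK_g$ is generated by isobaric quotients of polynomials in Eisenstein series. These series have weights greater than $g+1$. Theta series of large enough rank generate $\KK_g$ as well \cite{fr2}, and B\"ocherer \cite{bo} proved that they span all modular forms of weight $k$ when $k>2g$ and $4\mid k$. Explicit generators of the ring of modular forms are known for $g\le3$ \cite{ig,ts}.

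We ask how small the weight of the generators can be. By work of Resnikoff \cite{re} and Freitag \cite{fr1}, modular forms of weight $k<g/2$ are singular and are linear combinations of theta series. In this range there are no cusp forms, Eisenstein and Poincar\'e series diverge, and the dimension is bounded in terms of $k$ alone. We show that a tiny part of this range already determines $\KK_g$.

Let $\Phi_k$ be the rational map from $\Ag_g$ to projective space whose coordinates are the $\Theta_L$ with $\rk L=2k$. Let $\TT_{g,k}\subset\KK_g$ be the field generated by their quotients. Put
\begin{align*}
\beta(g)=\sqrt{\log g/\log\log g}.
\end{align*}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following hold for all $g\ge3$ and all $k$ divisible by $4$.
\begin{enumerate}
\item[(a)] If $k\ge C\beta(g)$, there are $N+1$ even unimodular lattices of rank $2k$ whose theta series of degree $g$ are algebraically independent.
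\item[(b)] If $k\ge C\log g\log\log g$, then $\TT_{g,k}=\KK_g$. In other words, $\Phi_k$ is birational onto its image.
\end{enumerate}
In the other direction:
\begin{enumerate}
\item[(c)] If there are $N+1$ algebraically independent modular forms for $\Gamma_g$ of weights at most $k$, then $k\ge(2-o(1))\beta(g)$ as $g\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
Parts (a) and (c) settle the order of the least weight of a full set of algebraically independent forms. For generators of $\KK_g$ we do not obtain the exact order, which lies between the bounds in (c) and (b). We know of no earlier upper bound sublinear in $g$ for either problem.
\end{remark}

\begin{remark}
Part (b) does not come from an embedding. All forms of weight $k$ vanish at an abelian variety having an automorphism whose determinant on the tangent space is not a $k$-th root of unity. So $\Phi_k$ has base points when $g$ is large compared with $k$. We compute its degree along the boundary divisor of $\Ag_g$. This divisor is not uniruled, which prevents the base points from contributing.
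\end{remark}

\begin{remark}
The closest earlier work is Freitag's theory of stable modular forms \cite{fr1}. Codogni and Shepherd-Barron \cite{cs} also compare theta series in consecutive degrees through the first Fourier--Jacobi coefficient, in their work on the Schottky problem. Ordering Fourier coefficients by a trace $\tr(TY)$ is a standard device, developed by Poor and Yuen \cite{py}. Lemma \ref{sv} is a variant of an inequality of Barnes and Cohn \cite{bc}. The averaging in Lemma \ref{plant} is the argument of Conway and Thompson \cite[Chapter II]{mh}. Lemma \ref{interp} is a peak section argument of H\"ormander's type.
\end{remark}

\section{Proof of Theorem \ref{main}}

We first collect the classical results that the argument needs, and four lemmata on lattices.

All lattices are positive definite. The norm of $x$ is $(x,x)$, a root is a vector of norm $2$, and $\mu(L)$ is the least nonzero norm in $L$. We write $\det L$ for the Gram determinant and $L^*$ for the dual. Unimodular lattices are integral, but may be odd. For a homomorphism $\phi$ of lattices, $\|\phi\|$ is its Hilbert--Schmidt norm and $\phi^*$ is its adjoint.

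\begin{enumerate}
\item[(F1)] A lattice of rank $r$ satisfies $\mu(L)\le r(\det L)^{1/r}$ (Minkowski). If it is unimodular, it has $r$ independent vectors of norm at most $r^2/\mu(L)$ \cite{ban}. A lattice splits uniquely as an orthogonal sum of indecomposable sublattices (Eichler, see \cite{mh}).

\item[(F2)] Give each class in a genus the weight $1/|\Aut|$. The odd unimodular lattices of rank $n$, and the even ones if $8\mid n$, have total weight $\exp(\frac14n^2\log n+O(n^2))$ \cite{mh}. The share of those with $\Aut\neq\{\pm1\}$ tends to $0$ as $n\to\infty$ \cite{ba}.

\item[(F3)] For a genus of even lattices $K$ of rank $s\ge6$, the Siegel--Weil formula \cite{we} computes the weighted average of the theta series of degree one with values in $\CC[K^*/K]$. It equals
\begin{align*}
\mathfrak e_0+\sum_{c>0,\ (c,d)=1}(c\tau+d)^{-s/2}u_{c,d}.
\end{align*}
The $u_{c,d}$ are translates of the basis vector $\mathfrak e_0$ under the Weil representation, hence unit vectors. Add the coordinates, put $\tau=4i$ and use $|4ci+d|\ge4$. This gives, with $C_0$ absolute,
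\begin{align}
\text{average of }\sum_{0\ne x\in K^*}e^{-4\pi(x,x)}\ \le\ C_0\,2^{-s}\sqrt{\det K}.\label{avg}
\end{align}

\item[(F4)] Modular forms of weight $k$ for $\Gamma_g$ are spanned by theta series if $k<g/2$ \cite{re,fr1}, and also if $k>2g$ and $4\mid k$ \cite{bo}.

\item[(F5)] For $g\ge7$ the variety $\Ag_g$ is of general type, and each prime divisor on it is the zero set of a modular form of positive weight \cite{mu}.

\item[(F6)] A divisor which is exceptional over a smooth variety is ruled (Abhyankar, see \cite[VI.1]{ko}).
\end{enumerate}

For fixed $g$, fact (F4) and multiplication by powers of $\Theta_{E_8}$ give $\TT_{g,k}=\KK_g$ for all large $k$ divisible by $4$. Hence it suffices to prove the theorem for large $g$.

\begin{lemma}\label{sv}
Let $\phi:\Lambda\to P$ be a homomorphism of lattices of rank $r\ge1$, with $\Lambda$ unimodular. Let $W=\Lambda\cap(\ker\phi)^\perp$. The nonzero singular values of $\phi$ satisfy $\prod s_i^2=\det\phi(\Lambda)\cdot\det W$. In particular
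\begin{align}
\|\phi\|^2\ge r\big(\det\phi(\Lambda)\big)^{1/r}\ge\mu(P).\label{energy}
\end{align}
\end{lemma}

\begin{proof}
The orthogonal projection of $\Lambda$ to the span of $W$ is $W^*$, and $\phi$ induces a bijection $W^*\to\phi(\Lambda)$. This gives the equality. Now use $\det W\ge1$, the inequality of the means, and (F1).
\end{proof}

Let $\cS(\Lambda,t)$ be the set of classes of even lattices $S$, including $0$, which admit a surjection $\phi:\Lambda\to S$ with $\|\phi\|^2\le t$. By (\ref{energy}), such an $S$ has rank $r\le t$ and $\det S\le(t/r)^r\le e^t$. The set is finite.

\begin{lemma}\label{plant}
Let $t$ be large, and let $n\ge21t$ be divisible by $8$. Every even lattice $S$ with $\rk S\le t$ and $\det S\le e^t$ is a primitive sublattice of an even unimodular lattice $L_S$ of rank $n$ whose orthogonal projection to $S^\perp$ has minimum greater than $t$.
\end{lemma}

\begin{proof}
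Put $s=n-\rk S\ge20t$. By \cite[Corollary 1.10.2]{ni} there is a genus of even lattices $K$ of rank $s$ whose discriminant form is opposite to that of $S$. Indeed the signature is correct modulo $8$, and $s$ exceeds the number of generators of $S^*/S$. By (\ref{avg}), the average number of nonzero $x\in K^*$ of norm at most $t$ is at most $C_0e^{4\pi t+t/2}2^{-20t}<1$. So some $K$ has $\mu(K^*)>t$. Glue $S$ and $K$ along their discriminant groups.
\end{proof}

\begin{lemma}\label{gap}
Let $\phi:\Lambda\to M$ be a surjection of unimodular lattices, and let $r=\rk M$. Either $\phi^*$ is an isometric embedding, or $\|\phi\|^2\ge r+\mu(M)^2/(6r)$.
\end{lemma}

\begin{proof}
The operator $A=\phi\phi^*$ is a positive definite endomorphism of $M$. Its eigenvalues satisfy $\prod a_i\ge1$, so $\sum\sqrt{a_i}\ge r$. Write $\|\phi\|^2=\sum a_i=r+\delta$. Then
\begin{align*}
\sum(\sqrt{a_i}-1)^2\le\delta,\qquad\sum(\sqrt{a_i}+1)^2\le4r+2\delta.
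\end{align*}
Suppose that $A\ne1$, and let $\rho$ be the rank of $A-1$. Lemma \ref{sv} for $A-1$, together with (F1), shows that the product of the nonzero numbers $|a_i-1|$ is at least $(\mu(M)/\rho)^\rho$. Hence $\sum|a_i-1|\ge\mu(M)$. By Cauchy--Schwarz, $\mu(M)^2\le\delta(4r+2\delta)$. This gives the claim when $\delta\le r$. When $\delta>r$ it follows from $\mu(M)\le r$.
\end{proof}

Suppose that $\Lambda$ is $\ZZ^g$ with a unimodular Gram matrix $Q$. For $\phi$ from $\Lambda$ to an integral lattice, $\|\phi\|^2=\tr(T_\phi Q^{-1})$ is an integer. Write $e(T)=\exp(\pi i\tr(TZ))$, where $Z$ is a complex symmetric matrix. At $\tau=Z+iyQ^{-1}$, the term of a theta series indexed by $\phi$ is
\begin{align}
e^{-\pi y\|\phi\|^2}e(T_\phi).\label{term}
\end{align}
For $S\in\cS(\Lambda,t)$ let $t_S$ be the least value of $\|\phi\|^2$ on surjections $\Lambda\to S$. Call the surjections attaining it minimal, and put
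\begin{align*}
p_S(Z)=\sum_{\phi\text{ minimal}}e(T_\phi).
\end{align*}

\begin{lemma}\label{blocks}
For large $g$ there are a unimodular lattice $\Lambda=\bigoplus\Lambda_i$ of rank $g$, a number $t$ of the order of $\beta(g)$, and a subset $\cP\subset\cS(\Lambda,t)$ with these properties.
\begin{enumerate}
\item[(i)] The lattices in $\cP$ have no roots, and all their inner products are even.
\item[(ii)] The point $Z=0$ is isolated in its fiber under the map $(p_S)_{S\in\cP}$.
\item[(iii)] For each $i$ the set $\cP$ contains a rescaling $S_i$ of $\Lambda_i$. It has $\Aut S_i=\{\pm1\}$, and its minimal surjections are $\pm\pr_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (\ref{avg}) to the odd unimodular lattices of rank $r$ with their forms doubled. The share of those with minimum at most $r/20$ is at most $C_0e^{\pi r/10}2^{-r/2}$, which tends to $0$. By (F2), for large $r$ there are at least $\exp(\frac15r^2\log r)$ classes with minimum greater than $r/20$ and with $\Aut=\{\pm1\}$. The last condition makes them indecomposable.

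Let $b$ be the least integer with $b^2\log b\ge5\log g$. It has the order of $\beta(g)$. Since $g\ge b^2$, we can write $g$ as a sum of terms equal to $b$ or $b+1$. Choose pairwise non-isometric lattices $\Lambda_i$ as above, of these ranks. By (F1) there is a basis $u_1,\dots,u_g$ of $\Lambda\otimes\mathbb Q$ in which each vector lies in some $\Lambda_i$ and has norm at most $21b$.

Put $d=10^6$ and $t=7db$. Consider the following pairs $(M,v)$:
\begin{itemize}
\item $M=\Lambda_i$, and $v$ is $0$, $u_\alpha$ or $u_\alpha+u_\gamma$, where $u_\alpha\neq u_\gamma$ lie in $\Lambda_i$;
\item $M=\Lambda_i\oplus\Lambda_j$ with $i\ne j$, and $v=u_\alpha+u_\gamma$, where $u_\alpha\in\Lambda_i$ and $u_\gamma\in\Lambda_j$.
\end{itemize}
Let $\cP$ consist of the groups $M$ with the forms $2d(x,x')+2(x,v)(x',v)$. Property (i) is clear.

Let $S$ come from $(M,v)$, and let $r=\rk M\le3b$. A surjection $\phi:\Lambda\to M$, viewed as a map to $S$, has squared norm $2d\|\phi\|^2+2(\phi^*v,\phi^*v)$. If $\phi^*$ is isometric, this equals
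\begin{align*}
2dr+2(v,v)\le2dr+168b\le t.
\end{align*}
Otherwise, by Lemma \ref{gap}, it is at least $2dr+2db/7200>2dr+168b$. So the minimal surjections are those with $\phi^*$ isometric. A unimodular sublattice is an orthogonal summand. By uniqueness of the splitting, the minimal surjections are therefore $\pm\pr_i$ in the first case and $\pm\pr_i\pm\pr_j$ in the second. This proves (iii).

Put $\xi_i=e(2dT_{\pr_i})$ and $x_{\alpha\gamma}=\exp(2\pi i\,u_\alpha^{\mathsf t}QZQu_\gamma)$. The functions $p_S/2$ are
\begin{align*}
\xi_i,\qquad\xi_ix_{\alpha\alpha},\qquad\xi_ix_{\alpha\alpha}x_{\gamma\gamma}x_{\alpha\gamma}^2,\qquad\xi_i\xi_jx_{\alpha\alpha}x_{\gamma\gamma}(x_{\alpha\gamma}^2+x_{\alpha\gamma}^{-2}).
\end{align*}
If they take the same values at $Z$ as at $0$, then $x_{\alpha\gamma}^2=1$ for all $\alpha,\gamma$. For small $Z$ this forces $Z=0$.
\end{proof}

We will use the following observation twice. Suppose that holomorphic maps $\Psi_y$ converge to $\Psi$ uniformly near $0$, and that $0$ is isolated in its fiber under $\Psi$. Then $0$ is isolated in its fiber under $\Psi_y$ for large $y$. Indeed, that fiber misses a small sphere around $0$, so its part inside the sphere is a compact analytic set, hence finite.

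\medskip
We turn to the theorem, beginning with (c). We may assume that $k<g/2$. By (F4) there are at least $N+1$ even unimodular lattices of rank at most $2k$. A finite subgroup of $GL_n(\ZZ)$ injects into $GL_n(\ZZ/3)$, so it has order at most $3^{n^2}$. By (F2) the number of these lattices is at most $\exp(k^2\log k+O(k^2))$. Hence $k^2\log k\ge(2-o(1))\log g$, which implies (c).

\medskip
Next we prove (a), with the refinement that \emph{for large $g$ the lattices can be chosen without roots}. Take $\Lambda,t,\cP$ from Lemma \ref{blocks}, and let $2k\ge21t$. For each $S\in\cS(\Lambda,t)$ without roots, take $L_S$ of rank $2k$ from Lemma \ref{plant}. It has no roots either.

If $\phi:\Lambda\to L_S$ has $\|\phi\|^2\le t$, then its projection to $S^\perp$ vanishes by (\ref{energy}). So $\phi(\Lambda)\subset S$. Let $R_S$ be the sum of the terms (\ref{term}) over the surjections $\Lambda\to S$ with $\|\phi\|^2\le t$. We obtain
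\begin{align*}
\Theta_{L_S}=\sum_{S'\subset S}R_{S'}+(\text{terms with }\|\phi\|^2>t).
\end{align*}
Isometric embedding is a partial order on classes, and no proper sublattice of $S$ is isometric to $S$. So this system is unitriangular. For $S\in\cP$ we get a combination $F_S$ of the $\Theta_{L_{S'}}$ whose terms with $\|\phi\|^2\le t$ add up to $R_S$. As $y\to\infty$,
\begin{align*}
e^{\pi yt_S}\frac{F_S}{\Theta_{L_0}}(Z+iyQ^{-1})\longrightarrow p_S(Z)
\end{align*}
uniformly near $Z=0$.

By Lemma \ref{blocks}(ii) and the observation, the rational map defined by the $\Theta_{L_S}$ has an isolated point in some fiber. It is therefore generically finite, and the quotients $\Theta_{L_S}/\Theta_{L_0}$ contain a transcendence basis of $\KK_g$. The corresponding $N+1$ theta series satisfy no homogeneous relation. They satisfy no relation at all, because forms of distinct weights are linearly independent. This proves (a).

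\medskip
Part (b) needs three more lemmata. The first two show that $\Phi_k$ cannot contract a divisor very much. For this we leave three rows and columns of $\tau$ in the interior, and write
\begin{align*}
\tau=\begin{pmatrix}\sigma&z\\ z^{\mathsf t}&\tau'\end{pmatrix},\qquad\sigma\in\HH_3,\quad\tau'\in\HH_{g'}.
\end{align*}
Let $S$ be an even lattice. For $\nu\in(S^*/S)^3$ and $\zeta\in(S\otimes\CC)^3$ put
\begin{align*}
\theta_\nu(\sigma,\zeta)=\sum_{x\in\nu}\exp\Big(\pi i\sum_{a,a'}\sigma_{aa'}(x_a,x_{a'})+2\pi i\sum_a(x_a,\zeta_a)\Big).
\end{align*}
These functions form a basis of sections of an ample line bundle on $X_\sigma\otimes S$, where $X_\sigma$ is the abelian variety with period matrix $\sigma$. Let $E_S$ be the space of $\Aut S$-invariant vectors $c=(c_\nu)$, and put $\vartheta_c=\sum c_\nu\theta_\nu$.

In a theta series, decompose the first three vectors into their components along the span of the last $g'$ vectors and orthogonal to it. This shows that a linear combination $F$ of theta series has an expansion
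\begin{align}
F(\tau)=\sum_S\ \sum_{\phi:\ZZ^{g'}\twoheadrightarrow S}\vartheta_{f_S(\sigma)}(\sigma,\phi z)\exp\big(\pi i\tr(T_\phi\tau')\big).\label{fj}
\end{align}
Here $S$ runs over classes of even lattices, $\phi$ is applied to the rows of $z$, and the holomorphic maps $f_S:\HH_3\to E_S$ do not depend on $g'$.

In the Satake compactification of $\Ag_3$, the boundary and the locus with automorphisms other than $\pm1$ have codimension at least $2$. A general linear section gives a complete curve avoiding both. Fix such a curve, and a compact set $\mathcal C\subset\HH_3$ mapping onto it.

\begin{lemma}\label{interp}
There is an absolute constant $C_1$ with the following property. Let $\Lambda$ be unimodular, $t\ge1$, $\sigma_0\in\mathcal C$, and let $k\ge C_1t$ be divisible by $4$. Then $F\mapsto(f_S(\sigma_0))_S$ maps the linear combinations of theta series of rank $2k$ onto $\bigoplus_{S\in\cS(\Lambda,t)}E_S$.
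\end{lemma}

\begin{proof}
Fix $r\le t$ and put $G=r+3$. By (F4), a cusp form of degree $G$ and weight $k$ is a combination of theta series, and this combination has $f_S=0$ for $\rk S<r$. By triangularity in $r$, it is enough to show that these cusp forms map onto the sum of the $E_S$ with $S\in\cS(\Lambda,t)$ of rank $r$. From now on $S$ runs over these classes. When $r=0$ the matrix $V$ below is absent.

\emph{An open set which embeds.} For $\tau\in\HH_G$ put
\begin{align*}
V=\im\tau'-(\im z)^{\mathsf t}(\im\sigma)^{-1}\im z,\qquad
m(V)=\inf_{0\ne W\subset\ZZ^r}\frac{\log\det(V|_W)}{\rk W}.
\end{align*}
Let $B\subset\HH_3$ be a geodesic ball around $\sigma_0$ which is disjoint from its translates by $\Gamma_3\setminus\{\pm1\}$. Give period lattices the metric of their polarization. Choose $R\ge1$ so that $R^{\rk W}\det W>1$ for all nonzero sublattices $W$ of the period lattices of points of $B$. The radius of $B$ and the number $R$ can be chosen independently of $\sigma_0\in\mathcal C$. Let
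\begin{align*}
U=\{\tau\in\HH_G:\ \sigma\in B,\ m(V)>\log R\}.
\end{align*}

The period lattice $\ZZ^G+\tau\ZZ^G$ contains the isotropic sublattice $I=0\times\ZZ^r\subset\ZZ^G$. Filter it by $I$ and its symplectic orthogonal. The three graded pieces are the lattice with Gram matrix $V^{-1}$, the period lattice of $\sigma$, and the lattice with Gram matrix $V$. The determinant of a sublattice is at least the product of the determinants of its graded pieces.

Let $\tau\in U$. Then $R^{\rk W}\det W>1$ for nonzero sublattices of the last two pieces. For a primitive $W\subsetneq I$ with annihilator $W^\circ\subset\ZZ^r$, we have
\begin{align*}
\det W=\det I\cdot\det(V|_{W^\circ})>R^{r-\rk W}\det I.
\end{align*}
It follows that $I$ is the unique sublattice of the period lattice which minimizes $R^{\rk W}\det W$. So an element $\gamma\in\Gamma_G$ with $\gamma U\cap U\ne\emptyset$ preserves $I$, and its image in $\Gamma_3$ is $\pm1$. Let $H$ be the group of elements with these two properties. It preserves $U$, and $H\backslash U$ embeds in $\Ag_G$.

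\emph{A concentrated function.} Let $c=(c_S)\ne0$ with $c_S\in E_S$, and put
\begin{align*}
f(\tau)=\det(\sigma-\bar\sigma_0)^{r/2-k}\sum_S\ \sum_{\phi:\ZZ^r\cong S}\vartheta_{c_S}(\sigma,\phi z)\exp\big(\pi i\tr(T_\phi\tau')\big).
\end{align*}
This function is holomorphic and $H$-invariant. Compute its Petersson norm of weight $k$ on $H\backslash\HH_G$, integrating first over $\operatorname{Re}\tau'$ and $z$. Distinct pairs $(T_\phi,\nu)$ are orthogonal, and the Gaussian integral in $z$ gives a factor $\det(\im\sigma)^{r/2}$. After unfolding the sum over $GL_r(\ZZ)$, the contribution of a class $S$ with Gram matrix $T$ is a constant multiple of the finite measure
\begin{align*}
\left(\frac{\det\im\sigma}{|\det(\sigma-\bar\sigma_0)|^2}\right)^{k-r/2}d\mathrm{vol}(\sigma)\cdot(\det V)^{k-r-4}e^{-2\pi\tr(TV)}dV,
\end{align*}
where $d\mathrm{vol}$ is the invariant measure on $\HH_3$.

The first factor concentrates at $\sigma_0$ as $k-r/2\to\infty$. Under the second, $4\pi T^{1/2}VT^{1/2}$ is distributed as $A^{\mathsf t}A$, where $A$ is a standard Gaussian matrix of size $(2k-r-7)\times r$. The least singular value of $A$ is at least $\sqrt{2k-r-7}-\sqrt r-s$ with probability at least $1-e^{-s^2/2}$ \cite[Theorem II.13]{ds}. Hence, for large $C_1$, we have $V\ge\frac k{4\pi}T^{-1}$ with probability close to $1$.

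Now $T^{-1}$ is a Gram matrix of $S^*$. If $W\subset S^*$ is primitive, then $W^*$ is an orthogonal projection of $S$. Applying (\ref{energy}) to $\Lambda\to S\to W^*$ gives $\det W\ge t^{-\rk W}$. So $V\ge\frac k{4\pi}T^{-1}$ implies $m(V)\ge\log(k/4\pi t)$. For large $C_1$ we conclude that at least half of $\|f\|^2$ comes from the set $U'$ on which $m(V)\ge\log R+2$ and $\sigma$ lies in the ball of half the radius of $B$.

\emph{A cusp form.} We use the complete K\"ahler form $\omega=-i\partial\bar\partial\log\det\im\tau$. The matrices $\sigma$ and $V^{-1}$ are principal submatrices of $\tau$ and $(\im\tau)^{-1}$. Hence $\sigma$ and $m(V)$ are Lipschitz functions of $\tau$, with constants independent of $G$. So there is an $H$-invariant function $0\le\chi\le1$, equal to $1$ on $U'$ and supported in $U$ at positive distance from its complement, whose Lipschitz constant is absolutely bounded.

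View $\chi f$ as a section of weight $k$ on $\Ag_G$. The line bundle of weight $k$ is the canonical bundle twisted by a bundle of curvature $(k-G-1)\omega$. Apply H\"ormander's estimate for complete K\"ahler manifolds \cite{de} on a finite Galois cover, and average. This gives $u$ with
\begin{align*}
\bar\partial u=f\,\bar\partial\chi,\qquad\|u\|^2\le\frac{\|f\,\bar\partial\chi\|^2}{k-G-1}<\frac14\|f\|^2,
\end{align*}
provided that $C_1$ is large. Then $F=\chi f-u$ is a square integrable modular form of weight $k\ge G$, hence a cusp form. Its Petersson pairing with $f$ over $H\backslash U$ has absolute value at least $\frac12\|f\|^2-\|u\|\,\|f\|>0$.

By the orthogonality used above and the mean value property on $B$, this pairing depends on $F$ only through the vectors $f_S(\sigma_0)$. Thus every $c\ne0$ defines a nonzero functional on the image of the cusp forms in $\bigoplus E_S$, and the functional depends antilinearly on $c$. Comparing dimensions shows that the image is the whole space.
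\end{proof}

\begin{lemma}\label{div}
Let $g$ be large and $k\ge C\beta(g)$, with $C$ a large absolute constant and $4\mid k$. Every prime divisor $D\subset\Ag_g$ contains a point at which $\Phi_k$ is defined and its fiber has local dimension at most $6$.
\end{lemma}

\begin{proof}
Take $\Lambda,t,\cP$ from Lemma \ref{blocks} in rank $g-3$. A modular form of positive weight has a zero on every complete curve. By (F5), for each $y>0$ there is therefore $\sigma_y\in\mathcal C$ such that $\operatorname{diag}(\sigma_y,iyQ^{-1})$ lies over $D$. Let $y\to\infty$ along a sequence for which $\sigma_y$ has a limit $\sigma_\infty$.

The surjection of Lemma \ref{interp} depends continuously on $\sigma_0$, so it has a continuous right inverse near $\sigma_\infty$. Let $S\in\cP\cup\{0\}$, and let $c$ run over a basis of $E_S$. We get combinations $F^y_{S,c}$ of theta series, with bounded coefficients, which satisfy $f_S(\sigma_y)=c$ and $f_{S'}(\sigma_y)=0$ for the other $S'\in\cS(\Lambda,t)$. By (\ref{fj}), uniformly near $(z,Z)=(0,0)$,
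\begin{align*}
e^{\pi yt_S}F^y_{S,c}\begin{pmatrix}\sigma_y&z\\ z^{\mathsf t}&Z+iyQ^{-1}\end{pmatrix}
\longrightarrow\sum_{\phi\text{ minimal}}\vartheta_c(\sigma_\infty,\phi z)\,e(T_\phi).
\end{align*}
For $S=0$ the limit is a nonzero constant. So $\Phi_k$ is defined at our points for large $y$, and we may divide by this form.

By Lemma \ref{blocks}(i), the form of $S\in\cP$ is twice an integral form. If $\theta$ is a theta function for the latter, the products $\theta(a+\zeta)\theta(a-\zeta)$ are even theta functions for $S$. As $a$ varies they have no common zero. So the even theta functions define a finite morphism on $X_{\sigma_\infty}\otimes S$. Averaging over $\Aut S$ also gives $c\in E_S$ with $\vartheta_c(\sigma_\infty,0)\ne0$.

Suppose that all the limits take the same values at a small $(z,Z)$ as at $(0,0)$. For $S=S_i$ the limits span the functions $\xi_i\,\vartheta(\pr_iz)$ with $\vartheta$ even. Hence $\pr_iz=0$ for all $i$, that is, $z=0$. Lemma \ref{blocks}(ii) then gives $Z=0$.

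By the observation, for large $y$ our point is isolated in the intersection of its fiber with the slice $\sigma=\sigma_y$. This slice has codimension $6$.
\end{proof}

Now expand a theta series of degree $g+1$ in $q=\exp(2\pi i\tau_{g+1,g+1})$:
\begin{align}
\Theta_L(\tau)+\psi_L(\tau,z)\,q+O(q^2),\qquad\tau\in\HH_g,\quad z\in\CC^g.\label{first}
\end{align}
The coefficient $\psi_L$ is a sum over the roots of $L$. For fixed $\tau$ it is a theta function of order two on $X_\tau$.

\begin{lemma}\label{kummer}
Let $g$ be large and $k\ge C\log g\log\log g$, with $C$ a large absolute constant and $4\mid k$. For very general $\tau$, the $\psi_L$ with $\rk L=2k$ map $X_\tau/\pm1$ birationally onto its image.
\end{lemma}

\begin{proof}
Put $m=\lceil\log_2g\rceil+3$ and $t=\lceil2m\log m\rceil$. Choose $m$ consecutive integers $a,\dots,a+m-1$ in $(3t/8,t/2]$. For a subset $\{a_1,\dots,a_r\}$ of them, let $S$ have basis $v_0,\dots,v_r$ with
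\begin{align*}
(v_0,v_0)=2,\qquad(v_0,v_j)=1,\qquad(v_j,v_l)=2a_j\delta_{jl}\qquad(j,l\ge1).
\end{align*}
For $x=\sum c_jv_j$ we have
\begin{align}
(x,x)-\tfrac12(x,v_0)^2=\sum_{j\ge1}2a_jc_j^2-\tfrac12\Big(\sum_{j\ge1}c_j\Big)^2\ge\tfrac58t\sum_{j\ge1}c_j^2.\label{short}
\end{align}
So $S$ is positive definite, and $\det S\le2t^m\le e^t$. Take $L=L_S$ of rank $2k$ from Lemma \ref{plant}. Its vectors of norm at most $t$ lie in $S$. By (\ref{short}) its only roots are $\pm v_0$.

Let $\tau=\operatorname{diag}(\tau_1,\dots,\tau_g)$, so that $X_\tau=\prod X_{\tau_i}$. Then
\begin{align*}
\psi_L=2\prod_i\big(h_0(\tau_i)\theta_0(\tau_i,z_i)+h_1(\tau_i)\theta_1(\tau_i,z_i)\big),
\end{align*}
where, for $\epsilon=0,1$,
\begin{align*}
\theta_\epsilon(w,z)=\sum_{j\equiv\epsilon\ (2)}e^{\pi ij^2w/2+2\pi ijz},\qquad
h_\epsilon(w)=\sum_{x\in L,\ (x,v_0)=\epsilon}e^{\pi i((x,x)-\epsilon/2)w}.
\end{align*}
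By (\ref{short}), the vectors of norm at most $t$ in the sums $h_\epsilon$ are $0$, the $v_j$ and the $v_0-v_j$, with $j\ge1$. Hence $\rho=h_1/h_0$ satisfies
\begin{align*}
e^{\pi iw/2}\rho(w)=2\sum_je^{2\pi ia_jw}+(\text{powers of }e^{2\pi iw}\text{ of exponent}>t/2).
\end{align*}
Use $g$ different subsets containing $a$, and the subsets $\{a+1\}$ and $\{a+2\}$. We get distinct meromorphic functions $\rho_1,\dots,\rho_{g+2}$. The first $g$ have a common leading term, which differs from those of the last two.

\emph{A product of elliptic curves.} Let $\tau_1,\dots,\tau_g$ be general. The functions $u_i=-\theta_0/\theta_1$ are coordinates on $\prod(X_{\tau_i}/\pm1)=(\PP^1)^g$. Up to constants, our $g+2$ theta functions are the sections
\begin{align*}
s_l=\prod_i\big(u_i-\rho_l(\tau_i)\big)
\end{align*}
of $\mathcal O(1,\dots,1)$. At most $g$ of them vanish at any point, so they define a finite morphism.

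The common zeros of $s_1,\dots,s_g$ are the reduced points $u_i=\rho_{\pi(i)}(\tau_i)$, where $\pi$ is a permutation. Divide the value of $s_{g+1}/s_{g+2}$ at such a point by its value for $\pi=1$. The result is
\begin{align*}
\prod_i\frac{(\rho_{\pi(i)}-\rho_{g+1})(\rho_i-\rho_{g+2})}{(\rho_{\pi(i)}-\rho_{g+2})(\rho_i-\rho_{g+1})}(\tau_i).
\end{align*}
If $\pi(i)\ne i$, the $i$-th factor tends to $1$ at the cusp and is not identically $1$, so it is not constant. The product therefore differs from $1$ when $\pi\ne1$. So the finite morphism has a fiber which is one reduced point, and it maps $(\PP^1)^g$ birationally onto its image.

\emph{Deformation.} Call this diagonal matrix $\tau_0$. Let $\Delta\subset\HH_g$ be a small disc through $\tau_0$ in a very general direction, and let $\mathcal X\to\Delta$ be the universal family. Our sections have no common zero on $\mathcal X$, so they define a finite morphism $\Psi:\mathcal X\to\PP^{g+1}\times\Delta$.

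Let $\mathcal Z$ be the union of the $(g+1)$-dimensional components of $\{(x,x'):\Psi(x)=\Psi(x')\}$ other than the graphs of $\pm1$. Each of them surjects onto $\Delta$. We must show that $\mathcal Z$ is empty.

By the previous step, its fiber over $\tau_0$ is a cycle $\sum n_\varepsilon\Gamma_\varepsilon$ with $n_\varepsilon\ge0$, where $\Gamma_\varepsilon$ is the graph of $\varepsilon\in\{\pm1\}^g$. We have $n_{\pm1}=0$, because $\Psi$ is even and is an immersion at a general point of $X_{\tau_0}$.

For very general $\tau\in\Delta$ the Hodge group of $X_\tau$ is $Sp_{2g}$, which acts absolutely irreducibly on the primitive part of $H^2$. So the correspondence $\mathcal Z_\tau$ acts on this part by a scalar. Its class is constant, so the same holds at $\tau_0$. There it acts by $\sum n_\varepsilon$ on the difference of the point classes of two elliptic factors, and by $\sum n_\varepsilon\varepsilon_i\varepsilon_j$ on $H^1(X_{\tau_i})\otimes H^1(X_{\tau_j})$. Hence $\sum n_\varepsilon(1-\varepsilon_i\varepsilon_j)=0$ for all $i\ne j$, and all $n_\varepsilon$ vanish.
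\end{proof}

We can now prove (b). Fix $g_0\ge7$ such that Lemmata \ref{div} and \ref{kummer} and the refinement of (a) hold in all degrees at least $g_0$. If $C$ is large, then $\TT_{g_0,k}=\KK_{g_0}$, and $k$ satisfies the hypotheses of those statements in every degree between $g_0$ and $g$. By induction we may assume that $g>g_0$ and $\TT_{g-1,k}=\KK_{g-1}$. Write $\TT=\TT_{g,k}$. By (a), the extension $\KK_g/\TT$ is finite.

Let $v$ be the valuation of $\KK_g$ given by the order in $q=\exp(2\pi i\tau_{gg})$. It belongs to the boundary divisor of Mumford's partial compactification \cite{mu}. Its residue field $\kappa$ is the function field of the universal Kummer variety over $\Ag_{g-1}$. This variety is not uniruled, since neither its base nor its general fiber is.

\emph{Step 1: over $\TT$, the valuation $v$ has ramification index and residue degree $1$.} Choose lattices $L_0,L_1,\dots,L_{N-g}$ of rank $2k$ without roots whose theta series of degree $g-1$ are algebraically independent. Put $f_L=\Theta_L/\Theta_{L_0}\in\TT$, and let a bar denote the same object in degree $g-1$. Since $\psi_{L_i}=0$, expansion (\ref{first}) gives
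\begin{align*}
f_L=\bar f_L+\frac{\psi_L}{\bar\Theta_{L_0}}\,q+O(q^2),\qquad f_{L_i}=\bar f_{L_i}+O(q^2).
\end{align*}
The $\bar f_L$ generate $\KK_{g-1}$, so the residue field of $\TT$ contains $\KK_{g-1}$.

Let $P_L$ be the irreducible polynomial relating $\bar f_L$ to $\bar f_{L_1},\dots,\bar f_{L_{N-g}}$. Then
\begin{align*}
P_L(f_L,f_{L_1},\dots,f_{L_{N-g}})=c_L\,\frac{\psi_L}{\bar\Theta_{L_0}}\,q+O(q^2),
\end{align*}
where $c_L\in\KK_{g-1}$ is the value of the derivative of $P_L$ in its first variable. This value is nonzero. So $\TT$ contains elements of valuation $1$, and its residue field contains all quotients of nonzero $\psi_L$. By Lemma \ref{kummer} this residue field is $\kappa$.

\emph{Step 2: $v$ is the only extension of $v|_\TT$ to $\KK_g$.} Let $v'$ be an extension. Extend it further to the function field of a smooth projective toroidal compactification of the level $3$ cover of $\Ag_g$ \cite{fc}. The residue field of the resulting divisorial valuation is finite over $\kappa$, hence not uniruled. By (F6), its center is a divisor.

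A boundary divisor corresponds to a ray of semidefinite forms of some rank $r$. It is birational to a finite quotient of a torus bundle of relative dimension $r(r+1)/2-1$, so it is uniruled if $r\ge2$. The boundary divisors with $r=1$ all induce $v$ on $\KK_g$. So if $v'\ne v$, then $v'$ is the valuation of a prime divisor $D\subset\Ag_g$.

Since $v'$ and $v$ agree on $\TT$, the quotients of theta series restricted to $D$ generate a field isomorphic to $\KK_{g-1}$. This field has transcendence degree $N-g$. Wherever $\Phi_k$ is defined on $D$, its fibers therefore have local dimension at least $g-1\ge7$. This contradicts Lemma \ref{div}.

The degree $[\KK_g:\TT]$ is the sum, over the extensions of $v|_\TT$, of the ramification index times the residue degree. By Steps 1 and 2 it equals $1$. This proves (b), and with it Theorem \ref{main}.

\end{document}
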